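# The boundary of Outer space is a wedge of (2n−3)-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the simplicial boundary of Outer space of rank $n$, equivalently the complex of free factor systems of $F_n$, is homotopy equivalent to an infinite wedge of spheres of dimension $2n-3$. This answers a question of Brück and Gupta and proves the $\mathrm{Out}(F_n)$-analogue of Rognes' connectivity conjecture. More generally, the poset of relative free factor systems of any finitely generated free product is Cohen–Macaulay. The resulting Steinberg module computes Kontsevich's commutative graph homology and the top-weight cohomology of the moduli space of curves.

## 1. Introduction

Culler–Vogtmann Outer space is a union of open simplices of the free splitting complex $\mathcal{FS}_n$. The remaining simplices form its *simplicial boundary* $\partial\mathcal{FS}_n$. The corresponding boundaries for $\mathrm{SL}_n(\mathbb Z)$ and for mapping class groups are the Tits building and the curve complex. These are wedges of spheres, by the theorems of Solomon–Tits and Harer. Brück and Gupta asked for the homotopy type of $\partial\mathcal{FS}_n$ [BG, Question 1.1].

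### Previous results

- Brück and Gupta [BG] proved that $\partial\mathcal{FS}_n$ is homotopy equivalent to the Handel–Mosher complex $\mathcal{FF}_n$ of free factor systems, which has dimension $2n-3$. They also proved that it is $(n-2)$-connected. This has remained the best general bound.
- For a free product $G=A_1*\dots*A_k*F_N$, the relative complex $\mathcal{FF}(G,\mathcal A)$ has dimension $2N+k-3$. Brück and Piterman [BP] proved that it is $\max\{N+k-4,\,N-2\}$-connected.
- Brück, Miller and Piterman [BMP] proved that a different complex, built from free factors rather than their conjugacy classes, is a wedge of $(2n-3)$-spheres. They proposed that $\mathcal{FF}_n$ should be $(2n-4)$-connected. Petersen and Wade [PW] proved an analogous result for handlebody groups.
- Brück [Br2] showed that adding to $\partial\mathcal{FS}_n$ all graphs that are not 3-edge-connected, together with their faces, gives a $(2n-3)$-connected inclusion. He records the sphericity of $\partial\mathcal{FS}_n$ as open, and as the $\mathrm{Out}(F_n)$-analogue of Rognes' connectivity conjecture [Ro]. Rognes' original conjecture is now known to fail for some Euclidean domains [CR].

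### New results

**Theorem A.** *For every $n\ge2$, the complexes $\partial\mathcal{FS}_n$ and $\mathcal{FF}_n$ are homotopy equivalent to a countably infinite wedge of spheres of dimension $2n-3$.*

**Theorem B.** *Let $G=A_1*\dots*A_k*F_N$ be finitely generated, with all $A_i$ nontrivial and $2N+k\ge3$. Let $\mathcal A=\{[A_1],\dots,[A_k]\}$. Then $\mathcal{FF}(G,\mathcal A)$ is homotopy Cohen–Macaulay of dimension $2N+k-3$, and it is not contractible. In particular, the simplicial boundary of the Outer space of $(G,\mathcal A)$ is homotopy equivalent to a nontrivial wedge of $(2N+k-3)$-spheres.*

Define the *Steinberg module* $\mathrm{St}_n=\widetilde H_{2n-3}(\partial\mathcal{FS}_n;\mathbb Z)$. Let $C_q=C_{q-1}(\mathcal{FS}_n,\partial\mathcal{FS}_n)$ be the chain complex of marked graphs, graded by the number $q$ of edges.

**Corollary C.** *Let $n\geq 2$.*

1. *Let $\Lambda\le\mathrm{Out}(F_n)$ and let $M$ be a $\Lambda$-module. If $\Lambda$ is torsion-free or $M$ is a $\mathbb Q$-vector space, then*
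$$H_q(C\otimes_\Lambda M)\cong H_{q-2n+1}(\Lambda;\mathrm{St}_n\otimes M).$$
*In particular, graph homology with any such coefficients vanishes below $2n-1$ edges.*
2. *If $\mathcal M_n$ is the moduli space of curves of genus $n$, then*
$$H_i(\mathrm{Out}(F_n);\mathrm{St}_n\otimes\mathbb Q)\cong \mathrm{Gr}^W_{6n-6}H^{4n-5-i}(\mathcal M_n;\mathbb Q).$$
*For $i=1$, this is dual to the weight $n$ part of the Grothendieck–Teichmüller Lie algebra $\mathfrak{grt}_1$.*
3. *$\mathrm{St}_n$ is not the dualizing module of $\mathrm{Out}(F_n)$.*

The link with $\mathfrak{grt}_1$ was anticipated, conditionally on sphericity, in [BMP, §1.5.4].

Question 1.1 of [BG] also concerns the boundary $\partial\mathcal{FS}^r_n$ of *reduced* Outer space. Vogtmann [Vo] showed that it is homotopy equivalent to the boundary of the Bestvina–Feighn bordification and that it is $(n-3)$-connected. We do not determine its homotopy type. A short separate argument shows that her bound is sharp, as suspected in [BG, §8.3].

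**Proposition D.** *The boundary of every rose simplex is nonzero in $\widetilde H_{n-2}(\partial\mathcal{FS}^r_n)$. This group surjects onto the Steinberg module of $\mathrm{GL}_n(\mathbb Q)$.*

### Method and credit

We give each graph a base vertex and resolve it by the contractible poset of all ways to cut that vertex into pieces. We then filter by the number $r$ of pieces.

- If $r\le n$, the cut graph cannot be a forest on the $r$ pieces. A canonical blow-up then shows that the associated graded complex is acyclic.
- If $r\ge n+1$, the partition lattice contributes degree $r-2\ge n-1$, and the graph has at least $n$ edges. The total degree is at least $2n-1$.

The idea comes from the theory of unmarked graph complexes in characteristic zero. The cancellation in Lemma 4.2 is the one used by Lambrechts and Volić [LV], following Kontsevich, to compute the cohomology of the operad of graphs. The count $r\ge n+1$ underlies Willwacher's degree bound for graph cohomology ([Wi]; see also [CILW, Appendix A]). Here we carry out this strategy integrally, for marked graphs, and with arbitrary vertex groups. Posets of equivariant partitions replace the operadic deformation complex.

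## 2. Definitions and quoted results

Let $G$ be a nontrivial finitely generated group. A *free factor system* is a finite set $\mathcal A=\{[A_1],\dots,[A_k]\}$ of conjugacy classes of nontrivial subgroups such that $G=A_1*\dots*A_k*F_N$ for suitable representatives. We allow $\mathcal A=\{[G]\}$, and we allow $\mathcal A=\emptyset$ when $G$ is free. The number $N$ is the *corank*. Put
$$d=d(G,\mathcal A)=2N+k-1.$$

Write $\mathcal A\sqsubseteq\mathcal B$ if every member of $\mathcal A$ is conjugate into a member of $\mathcal B$. Let $\mathcal{FF}(G,\mathcal A)$ be the poset of free factor systems strictly between $\mathcal A$ and $\{[G]\}$. Thus $\mathcal{FF}_n=\mathcal{FF}(F_n,\emptyset)$. If $d=0$ then $\mathcal A=\{[G]\}$, and if $d=1$ the poset is empty. We assume $d\ge2$.

A *free splitting* is a minimal simplicial $G$-tree $T$, not a point, with no inversions and trivial edge stabilizers. We require vertices with trivial stabilizer to have valence at least 3, and we identify equivariantly isomorphic trees. The nontrivial vertex stabilizers form a free factor system $\mathcal V(T)$.

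The free splittings with $\mathcal A\sqsubseteq\mathcal V(T)$ are the simplices of a finite-dimensional simplicial complex $\mathcal{FS}=\mathcal{FS}(G,\mathcal A)$. A splitting with $q$ edge orbits is a $(q-1)$-simplex, and its faces are obtained by collapsing edge orbits. We call $T$ *interior* if $\mathcal V(T)=\mathcal A$. The other simplices form the subcomplex $\partial\mathcal{FS}$.

We use four known results.

- **(F1)** $\mathcal{FF}(G,\mathcal A)$ has dimension $d-2$ [HM, §6].
- **(F2)** $\mathcal{FS}$ is contractible. See [Ha] for $\mathcal A=\emptyset$, [BG, Theorem C] for free groups, and [Br1, Chapter 4] in general.
- **(F3)** The order-reversing map $\mathcal V\colon\partial\mathcal{FS}\to\mathcal{FF}(G,\mathcal A)$ is a homotopy equivalence [BG, Proposition 6.1], [Br1, Proposition 4.30].
- **(F4)** $\mathcal{FF}(G,\mathcal A)$ is $\max\{N+k-4,N-2\}$-connected [BG, Theorem B], [BP, Theorem 1.2]. We use this only for simple connectivity.

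Put $C_q=C_{q-1}(\mathcal{FS},\partial\mathcal{FS};\mathbb Z)$. By (F2),
$$H_q(C)\cong\widetilde H_{q-2}(\partial\mathcal{FS}).\tag{1}$$
The main step is the following theorem, proved in Sections 3 and 4.

**Theorem 2.1.** *$H_q(C)=0$ for $q<d$.*

## 3. Trees with special vertices

We define *admissible trees* and their *special* vertices as follows.

- If $k\ge1$, an admissible tree is an interior splitting. Its special vertices are those with nontrivial stabilizer.
- If $k=0$, an admissible tree is a minimal free simplicial $G$-tree with a base vertex $x$, such that all vertices outside $Gx$ have valence at least 3. The special vertices are those in $Gx$, and they may have valence 2. Isomorphisms must preserve $x$.

The other vertices are *ordinary*. They have trivial stabilizer and valence at least 3.

There are $m=\max\{k,1\}$ orbits of special vertices. The graph $T/G$ is connected and has first Betti number $N$. Hence its number $q$ of edges satisfies
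$$q\ge N+m-1,\tag{2}$$
with equality exactly when there are no ordinary vertices.

Admissible trees are *rigid*, meaning that they have no nontrivial automorphisms. Indeed, an automorphism fixes every special vertex, and these span the tree by minimality.

An edge $e$ is *collapsible* if its endpoints lie in different orbits and are not both special. Collapsing its orbit then gives an admissible tree $T/e$. Two edge orbits can be collapsed in succession exactly when they form a forest in $T/G$ with at most one special vertex in each component. This condition does not depend on their order.

Let $\mathrm{or}(T)\cong\mathbb Z$ be generated by the orderings $(T;e_1,\dots,e_q)$ of the edge orbits, with permutations acting by their sign. Place it in degree $q$. Let $B=\bigoplus_T\mathrm{or}(T)$, summed over isomorphism classes of admissible trees, with differential
$$\partial(T;e_1,\dots,e_q)=\sum_{e_i\text{ collapsible}}(-1)^{i-1}(T/e_i;e_1,\dots,\widehat{e_i},\dots,e_q).\tag{3}$$

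**Lemma 3.1.** $H_*(B)\cong H_*(C)$.

*Proof.* If $k\ge1$, a codimension-one face of an interior splitting is interior exactly when the collapsed edge is collapsible. So $B=C$.

Let $k=0$, so that $G$ is free of rank at least 2. Forgetting the base vertex and erasing vertices of valence 2 turns an admissible tree $T$ into an interior splitting $\overline T$.

The tree $\overline T$ has no nontrivial equivariant automorphism. Such an automorphism preserves every axis, so it fixes the segment joining two disjoint axes. Its fixed set is then a nonempty invariant subtree, hence everything. Consequently the admissible trees over $\overline T$ correspond bijectively to the vertices and edges of $\overline T$. An edge corresponds to placing $x$ at its midpoint.

Define $\varepsilon\colon B\to C$ by forgetting $x$ if it has valence at least 3, and by zero otherwise. Suppose $x$ has valence 2. Collapsing either edge at $x$ gives $\overline T$, based at one of the two ends of the subdivided edge. These two terms have opposite signs in (3). Every other collapse leaves $x$ of valence 2. Thus $\varepsilon$ is a chain map.

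Filter both complexes by the number of edge orbits of $\overline T$. On the associated graded complexes, $\varepsilon$ is a direct sum of shifted copies of the augmentations $C_*(\overline T)\to\mathbb Z$. These are quasi-isomorphisms because trees are contractible. ∎

We will use the following inverse to a collapse. A *direction* at a vertex $v$ is a half-edge at $v$. The group $G$ acts freely on directions.

**Pulling off.** Let $v$ be special, and let $c$ be a set of at least two directions at $v$ lying in distinct $G$-orbits. If $k=0$, assume that $c$ omits some direction at $v$. The translates $gc$ are pairwise disjoint. For each $g\in G$, add a vertex $gu$ and an edge $[gv,gu]$, and move the half-edges in $gc$ from $gv$ to $gu$.

The result $T^c$ is a cocompact $G$-tree with trivial edge stabilizers. The new vertices have trivial stabilizer and valence at least 3. The vertex $v$ still has valence at least 2. This holds by assumption if $k=0$, and because its stabilizer is nontrivial if $k\ge1$. So $T^c$ has no leaves, and is therefore minimal and admissible. The new edge is collapsible, and collapsing it recovers $T$.

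## 4. The vanishing theorem

### 4.1. Cuts

Let $D(T)$ be the set of directions at the special vertices of an admissible tree $T$. It is a free $G$-set with finitely many orbits.

**Definition.** A *cut* of $T$ is a $G$-invariant partition $\pi$ of $D(T)$ such that:

1. each block consists of directions at a single vertex;
2. $G$ acts freely on the set of blocks;
3. if $k=0$, there are at least two orbits of blocks.

Condition 2 says that each block meets each $G$-orbit at most once. Let $r(\pi)$ be the number of orbits of blocks. Let $\Pi(T)$ be the poset of cuts, where $\pi\le\pi'$ if $\pi$ refines $\pi'$. If $\pi<\pi'$, then $r(\pi)>r(\pi')$.

The partition into singletons is a cut, and it is the least one. Hence **$\Pi(T)$ is contractible.**

Let $e$ be collapsible. Each special vertex of $T/e$ is the image of a unique special vertex $v$ of $T$. Send a direction at this vertex, along an edge $f$, to the direction at $v$ that points towards $f$ in $T$. This defines an equivariant surjection $D(T/e)\to D(T)$. For two successive collapses, the composite has the same description, so it does not depend on their order.

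Taking preimages of blocks sends a cut $\pi$ of $T$ to a cut $\pi/e$ of $T/e$. Concretely, if $e$ joins a special vertex to an ordinary vertex $u$, then the direction along $e$ is replaced in its block by the other directions at $u$. The blocks of $\pi$ and $\pi/e$ correspond equivariantly and bijectively. Therefore $r(\pi/e)=r(\pi)$, and collapse induces an isomorphism
$$\Pi(T)_{>\pi}\xrightarrow{\ \cong\ }\Pi(T/e)_{>\pi/e}.\tag{4}$$

Put $s=k$ if $k\ge1$, and $s=2$ if $k=0$. In both cases
$$2m-s=k.\tag{5}$$
We regard the empty set as a sphere of dimension $-1$.

**Lemma 4.1.** *If $r(\pi)=r$, then the reduced homology of $\Pi(T)_{>\pi}$ is free abelian and concentrated in degree $r-s-1$.*

*Proof.* If $k=0$, the poset is the proper part of the lattice of partitions of the $r$ blocks at $x$. It is classical that this is a wedge of $(r-3)$-spheres; see [Wac].

Let $k\ge1$, and let $V$ be the $G$-set of special vertices. Consider any free $G$-set $Y$ with $r$ orbits and an equivariant surjection $Y\to V$. Let $Q(Y)$ be the poset of invariant partitions of $Y$ whose blocks lie in fibres and are permuted freely, omitting the partition into singletons. Our poset is $Q(Y)$ for $Y$ the set of blocks of $\pi$. We show by induction on $r$ that $Q(Y)$ is homotopy equivalent to a wedge of $(r-k-1)$-spheres.

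If $r=k$, each fibre lies in one orbit, so $Q(Y)$ is empty.

If $r>k$, choose $y\in Y$ such that $Y'=Y\setminus Gy$ still surjects onto $V$. Let $Z\subset Q(Y)$ consist of the partitions whose restriction to $Y'$ has only singleton blocks. The non-singleton blocks of such a partition are the translates of one pair $\{y,y'\}$, where $y'\in Y'$ lies in the fibre of $y$. So $Z$ is a nonempty set of minimal elements.

On $Q(Y)\setminus Z$, let $\rho$ split off the elements of $Gy$ as singletons. This map preserves order and satisfies $\rho(\sigma)\le\sigma$. It is therefore a homotopy equivalence onto its image, which is a copy of $Q(Y')$. For each $z\in Z$, it restricts to an isomorphism $Q(Y)_{>z}\to Q(Y')$.

Thus $Q(Y)$ is obtained from $Q(Y)\setminus Z$ by attaching one cone for each $z\in Z$, along a subcomplex whose inclusion is a homotopy equivalence. It follows that $Q(Y)$ is homotopy equivalent to the join of $Q(Y')$ with the discrete set $Z$. This completes the induction. ∎

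Put $L(T,\pi)=\widetilde H_{r-s-1}(\Pi(T)_{>\pi})$, where $r=r(\pi)$. For each $r$, define a chain complex
$$X^r=\bigoplus_{(T,\pi):\ r(\pi)=r}\mathrm{or}(T)\otimes L(T,\pi).$$
It is graded by the number of edge orbits. Its differential is (3), combined with the isomorphisms induced by (4).

### 4.2. Cuts with few blocks

**Lemma 4.2.** *If $r<N+m$, then $X^r$ is acyclic.*

*Proof.* **Step 1: labelling.** Define $\widetilde X^r$ in the same way as $X^r$, using triples $(T,\pi,\lambda)$ in which $\lambda$ labels the orbits of blocks bijectively by $1,\dots,r$. By rigidity, the symmetric group $S_r$ acts freely on isomorphism classes of triples. Hence $\widetilde X^r$ is a bounded complex of free $\mathbb ZS_r$-modules, and its coinvariants are $X^r$. A bounded acyclic complex of free modules is chain contractible. So it suffices to show that $\widetilde X^r$ is acyclic.

**Step 2: the cut graph.** Given a triple, cut $T$ open by replacing each special vertex with one vertex for each block at it. Let $\Gamma$ be the quotient of the result by $G$. This is a finite graph whose edges are the edge orbits of $T$.

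The graph $\Gamma$ has *external* vertices $1,\dots,r$, coming from the blocks. Its remaining, *internal*, vertices have valence at least 3. Every component of $\Gamma$ contains an external vertex, since $T/G$ is connected.

The collapsible edges are exactly the non-loop edges of $\Gamma$ with at least one internal endpoint. Collapsing such an edge changes $\Gamma$ by contracting it.

**Step 3: pruning.** Put $\Gamma_1=\Gamma$, and proceed as follows for $i=1,\dots,r$.

- If vertex $i$ is isolated in $\Gamma_i$, delete it to obtain $\Gamma_{i+1}$.
- If vertex $i$ has valence 1 in $\Gamma_i$ and its neighbour is external, delete it and its edge to obtain $\Gamma_{i+1}$.
- Otherwise stop, and call $i$ the *pivot*.

We claim that a pivot exists. If not, every edge at an external vertex gets deleted, and so joins two external vertices. Then there are no internal vertices, by Step 2, and all edges get deleted. Each step deletes at most one edge, and the last step deletes none. Hence $q\le r-1<N+m-1$, contradicting (2).

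Suppose the pivot is $i$. The deleted edges join external vertices, so they are not collapsible. They include all edges at the vertices $1,\dots,i-1$. So for any collapsible $e$, the first $i-1$ pruning steps are the same in $\Gamma$ and in $\Gamma/e$, and $(\Gamma/e)_i=\Gamma_i/e$.

In particular, a collapse never decreases the pivot. The pivot therefore defines a finite filtration of $\widetilde X^r$. It suffices to prove that the graded piece $P_i$, spanned by the triples with pivot $i$, is acyclic.

**Step 4: cancellation.** Triples with pivot $i$ are of two types.

- *Type I.* Vertex $i$ has valence 1 in $\Gamma_i$. Its edge, the *stem*, leads to an internal vertex.
- *Type II.* Vertex $i$ has valence at least 2 in $\Gamma_i$, where loops count twice.

Contracting an edge not incident to $i$ leaves the valence of $i$ unchanged. Contracting a collapsible edge at $i$ increases it, because internal vertices have valence at least 3. So the type II triples span a subcomplex of $P_i$. The component of the differential from type I to type II is, up to sign, the collapse of the stem.

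Collapsing the stem is a bijection from type I triples to type II triples. To construct the inverse, take a type II triple and a block $b$ with label $i$. The elements of $b$ correspond to the half-edges of $\Gamma$ at $i$. Let $c\subset b$ consist of those that remain in $\Gamma_i$, so that $|c|\ge2$. Conditions 1–3 in the definition of a cut allow us to pull off $c$. In $T^c$, replace $c$ in the block $b$ by the direction along the new edge, and extend equivariantly.

The result is a type I triple with pivot $i$, whose stem is the new edge. Collapsing the stem recovers the given triple. Conversely, if we begin with a type I triple and collapse its stem, then $c$ consists exactly of the directions inherited from the ordinary end of the stem. So pulling off $c$ undoes the collapse.

The maps on the coefficient groups $L$ are isomorphisms by (4). Thus $P_i$ is the mapping cone of an isomorphism of chain complexes, and is acyclic. ∎

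### 4.3. Proof of Theorem 2.1

Form the double complex
$$W=\bigoplus_T\mathrm{or}(T)\otimes C_*(\Pi(T)).$$
A generator of bidegree $(q,p)$ is an admissible tree with $q$ ordered edge orbits, together with a chain of cuts $\pi_0<\dots<\pi_p$. One differential is the simplicial boundary in $\Pi(T)$. The other is (3), combined with $\pi\mapsto\pi/e$. They commute, and we form the total complex with the usual signs.

Each $\Pi(T)$ is contractible, so augmentation is a quasi-isomorphism $W\to B$. By Lemma 3.1, it suffices to show that $H_j(W)=0$ for $j<d$.

Filter $W$ by $r(\pi_0)$. Omitting $\pi_0$ from a chain strictly decreases this number, and all other terms of the differential preserve it. The filtration is finite, since the number of edge orbits is bounded. Its $r$-th graded piece is
$$W^r=\bigoplus_{(T,\pi):\ r(\pi)=r}\mathrm{or}(T)\otimes\widetilde C_{*-1}(\Pi(T)_{>\pi}),$$
where $\widetilde C$ denotes augmented chains. By Lemma 4.1, the homology of $W^r$ in the simplicial direction is concentrated in $p=r-s$, where it equals $X^r$. Therefore
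$$H_j(W^r)\cong H_{j-(r-s)}(X^r).$$

If $r<N+m$, this group vanishes for all $j$ by Lemma 4.2. If $r\ge N+m$, then by (2) and (5) it can be nonzero only when
$$j\ \ge\ (r-s)+(N+m-1)\ \ge\ 2N+2m-s-1\ =\ d.$$
So every graded piece has zero homology below degree $d$, and the same holds for $W$. ∎

## 5. The fundamental group

By (1) and Theorem 2.1, $\partial\mathcal{FS}$ is nonempty, and it is connected when $d\ge3$.

**Proposition 5.1.** *If $d\ge4$, then $\partial\mathcal{FS}$ is simply connected.*

*Proof.* By (F3) and (F4), this holds if $N\ge3$ or $N+k\ge5$. These cases include all those needed for Theorem A. Since $2N+k\ge5$, the remaining cases are $(N,k)=(2,2)$, $(1,3)$ and $(2,1)$.

In each case we use the fact that the union of $\partial\mathcal{FS}$ with the 2-skeleton of $\mathcal{FS}$ is simply connected, by (F2).

**The cases $(2,2)$ and $(1,3)$.** By (2), interior simplices have dimension at least 2, and interior triangles have no ordinary vertices. It suffices to show that the boundary of each interior triangle $T$ is null-homotopic in $\partial\mathcal{FS}$. We induct on the length $\ell$ of a shortest circuit in $T/G$. A circuit exists because $N\ge1$.

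Choose a vertex of a shortest circuit. Lift the two half-edges of the circuit at that vertex to directions at one vertex of $T$, and pull them off. This gives a tetrahedron with $T$ as a face. Its quotient graph has exactly one ordinary vertex, which is trivalent.

If $\ell=1$, the other three faces lie in $\partial\mathcal{FS}$. If $\ell>1$, the other interior faces are obtained by collapsing one of the two circuit edges at the ordinary vertex, so they have a circuit of length $\ell-1$. In either case the boundaries of the other three faces are null-homotopic in $\partial\mathcal{FS}$. Hence so is the boundary of $T$.

**The case $(2,1)$.** All vertices of $\mathcal{FS}$ lie in $\partial\mathcal{FS}$, and the interior 1-simplices are the roses with two petals. Call an interior triangle *stemmed* if the special vertex has valence 1 in its quotient graph. That graph then consists of one edge leading to an ordinary vertex with two loops. Let $Y$ be the union of $\partial\mathcal{FS}$, the roses and the stemmed triangles.

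Given any other interior triangle, pull off one lift of each half-edge at the special vertex. The other three faces of the resulting tetrahedron are stemmed or lie in $\partial\mathcal{FS}$. So the boundary of the given triangle is null-homotopic in $Y$. It follows that $Y$ is simply connected, and it suffices to retract $Y$ onto $\partial\mathcal{FS}$.

Let $\{\alpha,\beta\}$ be a rose, where the vertices $\alpha,\beta$ of $\mathcal{FS}$ correspond to its petals. The stemmed triangles $\{\alpha,\beta,\sigma\}$ containing it are obtained by choosing lifts of its four half-edges at a special vertex and pulling them off. Each such triangle gives an edge path $\alpha\sigma\beta$ in $\partial\mathcal{FS}$. We claim that the homotopy class of this path in $\partial\mathcal{FS}$, relative to its endpoints, does not depend on the lifts.

Let $\tau$ be the new vertex of $\mathcal{FS}$ obtained by pulling off only the two chosen lifts belonging to $\alpha$. Then $\{\alpha,\beta,\sigma,\tau\}$ is a simplex. In its quotient graph, $\sigma$ joins the special vertex to a vertex carrying the loop $\beta$, and $\tau$ joins that vertex to one carrying the loop $\alpha$.

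The faces $\{\alpha,\sigma,\tau\}$ and $\{\beta,\sigma,\tau\}$ lie in $\partial\mathcal{FS}$, since each is obtained by collapsing a loop. So $\alpha\sigma\beta$ is homotopic in $\partial\mathcal{FS}$ to $\alpha\tau\beta$, which does not depend on the lifts belonging to $\beta$. By symmetry, the class does not depend on the lifts belonging to $\alpha$ either. This proves the claim.

Now map each rose to one of its paths $\alpha\sigma\beta$. By the claim, this map extends over all stemmed triangles, giving the required retraction. ∎

## 6. Proofs of the main results

### Sphericity

By (1), Theorem 2.1, Proposition 5.1 and the Hurewicz theorem, $\partial\mathcal{FS}$ is $(d-3)$-connected. By (F1) and (F3), it is homotopy equivalent to the $(d-2)$-dimensional complex $\mathcal{FF}(G,\mathcal A)$. Hence
$$\partial\mathcal{FS}(G,\mathcal A)\ \simeq\ \mathcal{FF}(G,\mathcal A)\ \simeq\ \bigvee S^{d-2}.\tag{6}$$
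We show below that the wedge is nontrivial.

### The Cohen–Macaulay property

Let $\mathcal A\sqsubseteq\mathcal B\sqsubset\mathcal H=\{[H_1],\dots,[H_t]\}$, where $\mathcal H=\{[G]\}$ is allowed. We must show that the open interval $(\mathcal B,\mathcal H)$ has dimension $d(G,\mathcal B)-d(G,\mathcal H)-2$ and is homotopy equivalent to a wedge of spheres of that dimension.

The family $H_1,\dots,H_t$ is malnormal. By the Kurosh subgroup theorem, any free factor system below $\mathcal H$ therefore restricts to a free factor system of each $H_j$, and is the disjoint union of these restrictions. Conversely, any choice of free factor systems of the $H_j$ gives one of $G$. Writing $\mathcal B_j$ for the restrictions of $\mathcal B$, we obtain an isomorphism of closed intervals
$$[\mathcal B,\mathcal H]\cong\prod_j\,[\mathcal B_j,\{[H_j]\}].$$

Put $d_j=d(H_j,\mathcal B_j)$. The corank of $\mathcal B$ is the corank of $\mathcal H$ plus the sum of the coranks of the $\mathcal B_j$. Hence $\sum_jd_j=d(G,\mathcal B)-d(G,\mathcal H)$.

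Factors with $d_j=0$ are points and may be omitted. The proper part of every other factor has dimension $d_j-2$ and is a wedge of $(d_j-2)$-spheres. This is (6) if $d_j\ge2$, and the proper part is empty if $d_j=1$.

The proper part of a product of two bounded posets is homeomorphic to the suspension of the join of their proper parts [Wal]. So $(\mathcal B,\mathcal H)$ has dimension $\sum_jd_j-2$ and is a wedge of spheres of that dimension, as required.

### Proof of Corollary C

Interior simplices have finite stabilizers in $\mathrm{Out}(F_n)$. So $C$ is a bounded complex of free $\mathbb Z\Lambda$-modules if $\Lambda$ is torsion-free, and $C\otimes\mathbb Q$ is always a bounded complex of projective $\mathbb Q\Lambda$-modules. By (1) and (6), the only homology of $C$ is the free abelian group $\mathrm{St}_n$, in degree $2n-1$. Therefore
$$H_q(C\otimes_\Lambda M)\cong\mathrm{Tor}^{\mathbb Z\Lambda}_{q-2n+1}(\mathrm{St}_n,M)\cong H_{q-2n+1}(\Lambda;\mathrm{St}_n\otimes M).$$
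This proves part 1.

The complex $C\otimes_{\mathrm{Out}(F_n)}\mathbb Q$ computes Kontsevich's even commutative graph homology in loop order $n$ [CV, Proposition 27 and the following discussion]. Chan, Galatius and Payne [CGP] identify this homology at $q$ edges with $\mathrm{Gr}^W_{6n-6}H^{6n-6-q}(\mathcal M_n;\mathbb Q)$. Willwacher [Wi, Theorem 1.1] identifies its dual at $q=2n$ with the weight $n$ part of $\mathfrak{grt}_1$. Setting $q=2n-1+i$ proves part 2.

By [BF], a torsion-free finite-index subgroup $\Lambda$ is a duality group of dimension $2n-3$. Its dualizing module $D$ satisfies $H_{2n-3}(\Lambda;D)\cong H^0(\Lambda;\mathbb Z)\ne0$. But $C_q=0$ for $q>3n-3$, so part 1 gives $H_i(\Lambda;\mathrm{St}_n)=0$ for $i>n-2$. This proves part 3. ∎

### Non-contractibility for $k\ge1$

Let $x_1,\dots,x_N$ be a basis of $F_N$, and choose $1\ne a\in A_1$. Consider the $d$-element set
$$\Omega=\{A_2,\dots,A_k\}\cup\{x_1,ax_1,\dots,x_N,ax_N\}.$$
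For $I\subset\Omega$, let $\mathcal A_I$ consist of the conjugacy classes of the following subgroups:

- the subgroup generated by $A_1$, all $A_i\in I$, and all $x_j$ for which both $x_j$ and $ax_j$ lie in $I$;
- each $A_i\notin I$ with $i\ge2$;
- each $\langle y\rangle$ such that $I\cap\{x_j,ax_j\}=\{y\}$ for some $j$.

Replacing any $x_j$ by $ax_j$ defines an automorphism of $G$, so $\mathcal A_I$ is a free factor system. The map $I\mapsto\mathcal A_I$ preserves order. It is injective, since $\langle x_j\rangle$ and $\langle ax_j\rangle$ are not conjugate. Also $\mathcal A_\emptyset=\mathcal A$ and $\mathcal A_\Omega=\{[G]\}$.

The proper nonempty subsets of $\Omega$ thus give an embedded $(d-2)$-sphere in the $(d-2)$-dimensional complex $\mathcal{FF}(G,\mathcal A)$. Its homology class is nonzero.

### Non-contractibility for $k=0$

Let $G=F_n$, and let $\mathbb Q^{\det}$ be the representation of $\mathrm{Out}(F_n)$ given by the determinant on $H_1(F_n)$. Then $C\otimes_{\mathrm{Out}(F_n)}\mathbb Q^{\det}$ is the odd commutative graph complex [CV, Proposition 27]. Its homology in the top degree $3n-3$ is dual to the space of connected trivalent diagrams of loop order $n$ modulo the antisymmetry and IHX relations.

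This space is nonzero. The $\mathfrak{so}_3$ weight system is a linear functional on it, and its value on a planar graph is a nonzero multiple of the number of proper 3-edge-colourings [BN]. A cycle of length $2n-2$ with every second edge doubled is planar, has loop order $n$, and admits such a colouring. By Corollary C(1), $\mathrm{St}_n\ne0$. This completes the proof of Theorem B.

Finally, $\mathrm{St}_n$ is the group of top-dimensional cycles of the countable complex $\mathcal{FF}_n$. If it had finite rank, the supports of its elements would form a finite nonempty $\mathrm{Out}(F_n)$-invariant subcomplex. This subcomplex would contain a maximal chain, and hence the conjugacy class of a rank-one free factor. Such a class has infinite orbit, a contradiction. So $\mathrm{St}_n$ has countably infinite rank, and Theorem A follows from (6). ∎

## 7. The reduced boundary

The complex $\partial\mathcal{FS}^r_n$ consists of those $T\in\partial\mathcal{FS}_n$ for which $T/F_n$ has no separating edge.

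*Proof of Proposition D.* For such a $T$, let $U(T)\subset H_1(F_n;\mathbb Q)=\mathbb Q^n$ be the span of the vertex groups. It is nonzero, because some vertex group is a nontrivial free factor. It is proper, because $\mathbb Q^n/U(T)\cong H_1(T/F_n;\mathbb Q)$ and $T/F_n$ is not a tree. So $U$ is an order-reversing map from the poset of simplices of $\partial\mathcal{FS}^r_n$ to the Tits building of $\mathbb Q^n$.

Consider the rose of a basis $x_1,\dots,x_n$. The face obtained by collapsing the petals indexed by a proper nonempty set $I$ maps to the span of $\{x_i:i\in I\}$. So the barycentric subdivision of the boundary of the rose maps isomorphically onto the apartment of this basis. Apartments are nonzero in top homology, which proves the first claim.

Every basis of $\mathbb Z^n$ lifts to a basis of $F_n$, and the apartments of such bases generate the Steinberg module by the theorem of Ash and Rudolph [AR]. This proves surjectivity. ∎

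Whether $\partial\mathcal{FS}^r_n$ has homology above degree $n-2$ is not settled here.
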